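\documentclass[12pt]{amsart}
\usepackage{amssymb,latexsym}
\usepackage{fullpage}

\renewcommand{\thesubsection}{\thesection.\Alph{subsection}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\newtheorem{problem}[thm]{Problem}

\newcommand{\lra}{\longrightarrow}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\colim}{\mathop{\mathrm{colim}}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Rt}{\widetilde{R}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\epsilon}
\newcommand{\phat}{^{\wedge}_p}

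\begin{document}
\title{Fixed points and complete intersection spaces.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Smith theory preserves ellipticity. Suppose a finite $p$-group
acts on a simply connected finite complex whose mod $p$ loop space homology
has polynomial growth of degree $c$. Then the pro-$p$ fundamental group of
each component of the fixed set is $p$-adic analytic, of dimension $d$ say,
and its universal pro-$p$ cover is elliptic with growth of degree at most
$c-d$. The rational statement for torus actions is due to Allday. We regard
elliptic spaces as complete intersections, following Benson, Greenlees and
Shamir, and prove that this property localizes. There are applications to
Euler characteristics and to centralizers in finite groups.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\label{sec:intro}

\subsection{The context.}
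Smith theory asks which properties of a space pass to the fixed set of a
$p$-group. The model result is that the fixed set in a mod $p$ homology sphere
is a mod $p$ homology sphere \cite{Smith}. There are similar theorems for
projective spaces \cite[Chapter VII]{Bredon} and for products of two spheres
\cite{Su}, in which the possible cohomology rings are listed. For larger
products, or for homogeneous spaces, one cannot hope for lists, and one looks
instead for a structural property that is inherited.

All these spaces are {\em elliptic} in the sense of F\'elix, Halperin and
Thomas \cite{FHTspaces}: the homology of the loop space grows polynomially.
Over the rationals, and for actions of tori, Allday \cite{Allday} showed that
ellipticity is inherited by each component of the fixed set, and that the rank
of the odd homotopy does not increase. This is one of the basic tools in the
study of torus actions \cite[Chapter 3]{AP}. Its proof localizes a Sullivan
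model, and so depends on having strictly commutative cochains.

\subsection{The problem.}
We consider the corresponding question in characteristic $p$.
\begin{quote}
{\em If a finite $p$-group acts on a mod $p$ elliptic space, are the components
of the fixed set elliptic?}
\end{quote}
As far as we know this has been open even for an involution on a product of
three spheres. For instance, Smith's inequality for Betti numbers and the
inheritance of Poincar\'e duality \cite{AHP} would both allow the fixed set
to be a surface of genus two.

There are two difficulties. One is that there are no Sullivan models. The other
is that the fixed set in a simply connected space may have an infinite
non-abelian fundamental group (Example \ref{eg:Heisenberg}). We must decide what
ellipticity means for such a space, and we must be able to use it as a
hypothesis, since a general $p$-group has to be treated one composition factor at
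a time.

Our starting point is the idea of Benson, Greenlees and Shamir \cite{BGS}.
They treat the mod $p$ cochains $C^*(X)$ as a local ring with residue field
$k=\Fp$. Gulliksen \cite{Gulliksen} proved that a local ring $R$ is a complete
intersection precisely when $\Ext_R^*(k,k)$ grows polynomially, and they take
this condition, called {\em gci}, as a definition for spaces. They study it by
counting the steps needed to build one module from another. From this point of
view elliptic spaces are complete intersections, and the degree of growth is the
codimension. Since passage to fixed points is a form of localization, our
question becomes the counterpart of Avramov's theorem that a localization of a
complete intersection is a complete intersection \cite{Avramov}.

\subsection{The results.}
We call a complex {\em finite} if it is finite dimensional and its mod $p$
cohomology is a finite dimensional vector space. For a connected finite complex
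$X$ let
$$\Phi_n(X)\subseteq \Tor^{C^*(X)}(k,k)$$
be the part represented by words of length at most $n$ in the bar construction.
We say that $X$ is {\em gci of codimension $\leq c$} if
$\dim \Phi_n(X)=O(n^c)$. There is no restriction on the fundamental group. When
$X$ is simply connected the condition says that
$\sum_{i\leq n}\dim H_i(\Omega X)=O(n^c)$.

\begin{thm}
\label{thm:main}
Suppose a finite $p$-group $G$ acts on a connected finite complex $X$. If $X$ is
gci of codimension $\leq c$, then every component of $X^G$ is gci of codimension
$\leq c$.
\end{thm}

The proof depends on a structure theorem, which also explains what the
conclusion means. Write $\pi$ for the pro-$p$ completion of $\pi_1(X)$, and
$\Rt$ for the union of the cochain algebras of the covers of $X$ belonging to
the open subgroups of $\pi$. We think of $\Rt$ as the cochains on the universal
pro-$p$ cover, and of $\Tor^{\Rt}(k,k)$ as the cohomology of its loop space.

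\begin{thm}
\label{thm:structureintro}
A connected finite complex is gci of codimension $\leq c$ if and only if
\begin{enumerate}
\item $\pi$ is $p$-adic analytic, of dimension $d$ say,
\item $H^*(\Rt)$ is finite dimensional, and
\item the part of $\Tor^{\Rt}(k,k)$ in codegrees $\leq n$ has dimension
$O(n^{c-d})$.
\end{enumerate}
\end{thm}

For a product of $c$ spheres, for example, each simply connected component of
the fixed set of a $p$-group is elliptic, and the fundamental group of every
component has a pro-$p$ completion which is analytic of dimension at most $c$.
We will also deduce that in Theorem \ref{thm:main} no compact component has
negative Euler characteristic, and that if the classifying space of a finite
group is gci then so is that of the centralizer of any $p$-subgroup.

\subsection{Relation to other work.}
Besides the results already mentioned, the closest precedent is the theorem of
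Dwyer and Wilkerson \cite{DW} that centralizers in $p$-compact groups are
$p$-compact groups. In the language of \cite{BGS} this says that regularity
localizes. The spaces in \cite{BGS} have fundamental group a finite $p$-group,
and for simply connected spaces the structure of polynomially growing loop space
homology was found in \cite{FHTHopf}. Theorem \ref{thm:structureintro} links
that theory with Lazard's characterization of analytic groups \cite{Lazard},
which we use in the proof.

Counting fixed points by Tate cohomology goes back to Swan \cite{Swan}.
VandeBogert \cite{VandeBogert} has recently used the Tate construction on a tensor
square to prove Carlsson's conjecture at the prime $2$; that work concerns free
actions, and we do not use it. The relation between building modules and
composing maps that vanish in cohomology is due to Kelly \cite{Kelly}, and is
developed in \cite{ABIM}.

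\subsection{Organization of the paper.}
Section \ref{sec:growth} expresses the filtration $\Phi_n$ in terms of building
modules, and Section \ref{sec:covers} describes the modules which come from
covering spaces. In Section \ref{sec:structure} we prove Theorem
\ref{thm:structureintro}, in the relative form needed for induction.
Group actions first appear in Section \ref{sec:Smith}, which gives a Smith
inequality for the bar construction. Theorem \ref{thm:main} follows in Section
\ref{sec:main}, and Section \ref{sec:examples} contains applications and examples.

\subsection{Conventions.}
Throughout $k=\Fp$, and (co)homology has coefficients in $k$ unless we say
otherwise. Upper gradings are called {\em codegrees}, and $\dim$ of a graded
vector space is its total dimension.

A complex is a simplicial set, actions are simplicial, and $C^*$ denotes
normalized cochains. Up to equivariant homotopy this includes finite dimensional
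$G$-CW complexes and smooth actions on compact manifolds. We write $D\geq 1$ for
a bound on the dimension of the complex under discussion, so that its cochains
lie in codegrees $0,\ldots ,D$. Connected complexes have a base vertex.
Tensor products over a differential graded algebra (DGA) are derived.

\section{The growth condition}
\label{sec:growth}

In this section $R$ is a DGA over $k$ with an augmentation $\eps :R\lra k$,
and with $H^0(R)=k$ and $H^i(R)=0$ for $i<0$.

\subsection{The bar filtration.}
Write $B(M,R,M')$ for the normalized two-sided bar construction, and
$B_n(M,R,M')$ for the subcomplex of words of length $\leq n$. We abbreviate
$B(k,R,k)$ to $BR$, and put
$$T(R)=H^*(BR)=\Tor^R(k,k), \qquad
\Phi_n(R)=\mathrm{im}\,[H^*(B_nR)\lra T(R)].$$
These are invariant under quasi-isomorphism and commute with filtered colimits.
If $R$ were an ordinary local $k$-algebra, $\Phi_n(R)$ would be the sum of the
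groups $\Tor_i^R(k,k)$ for $i\leq n$. Thus the following is Gulliksen's condition.

\begin{defn}
A connected finite complex $X$ is {\em gci of codimension $\leq c$} if
$\dim \Phi_n(C^*(X))=O(n^c)$.
\end{defn}

A letter of codegree $i$ contributes $i-1$ to the codegree of a word. Filtering
by word length therefore gives the following facts.

\begin{lemma}
\label{lem:degrees}
(i) If $H^*(M)$ vanishes below codegree $m$, so does $H^*(k\otimes_RM)$.

(ii) If $R$ lies in codegrees $\leq D$, then $B_nR$ lies in codegrees
$\leq n(D-1)$.

(iii) If $H^1(R)=0$, then $T^{\leq n}(R)\subseteq \Phi_n(R)$. If in addition
$H^*(R)$ is of finite type, so is $T(R)$. \qed
\end{lemma}

For a simply connected finite complex $X$, the Eilenberg--Moore theorem gives
$T(C^*(X))\cong H^*(\Omega X)$. By (ii) and (iii) our definition then agrees with
the one in \cite{BGS}.

\subsection{Building.}
We say that an $R$-module is {\em built in $0$ steps} if it is equivalent to a sum
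of suspensions of $R$. It is {\em built in $n$ steps} if it is an extension, in the
derived category, of a module built in $n-1$ steps and one built in $0$ steps.
A {\em ghost} is a map which is zero in cohomology. If $L$ is built in $n$ steps
then, by induction on $n$, any composite of $n+1$ ghosts starting at $L$ is zero
\cite{Kelly}.

\begin{lemma}
\label{lem:build}
If $L$ is built in $n$ steps, then for any map $L\lra k$ the image of
$H^*(k\otimes_RL)\lra T(R)$ lies in $\Phi_n(R)$. For $L=B_n(R,R,k)$, which is built
in $n$ steps, the image is all of $\Phi_n(R)$.
\end{lemma}

\begin{proof}
Let $P=B(R,R,k)\simeq k$ and $P_m=B_m(R,R,k)$. The second statement holds
because $k\otimes_RP_n\simeq B_nR$. The map $H^*(P_m)\lra k$ is surjective, and
the usual contracting homotopy shows that its kernel maps to zero in
$H^*(P_{m+1})$. Hence
$$P\lra P/P_0\lra P/P_1\lra \cdots \lra P/P_n$$
is a sequence of $n+1$ ghosts, and any map $L\lra P$ lifts to $P_n$.
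\end{proof}

\subsection{Products.}
\label{subsec:products}
Suppose $R=C^*(Y)$, where $H^*(Y)$ is of finite type. The shuffle map
$BR\otimes BR\lra B(R\otimes R)$, the Eilenberg--Zilber equivalence of DGAs
$R\otimes R\simeq C^*(Y\times Y)$ and the diagonal of $Y$ give the standard
product on $T(R)$. It is natural in $Y$, it makes the coalgebra $T(R)$ into a Hopf
algebra, and
$$\Phi_a(R)\cdot \Phi_b(R)\subseteq \Phi_{a+b}(R).$$
The same is then true for filtered colimits of such cochain algebras.

A cocycle $x$ of positive codegree gives a primitive class $[x]\in T(R)$, its
{\em suspension}. If $\xi_1,\ldots ,\xi_m$ are linearly independent primitives,
then the $2^m$ products $\xi_{i_1}\cdots \xi_{i_s}$ with $i_1<\cdots <i_s$ are
linearly independent. Indeed, the reduced coproduct with $s$ factors kills the
shorter products, and takes $\xi_{i_1}\cdots \xi_{i_s}$ to the signed sum of the
permutations of $\xi_{i_1}\otimes \cdots \otimes \xi_{i_s}$.

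\section{Covers}
\label{sec:covers}

In this section and the next, $X$ is a connected finite complex and $\pi$ is the
pro-$p$ completion of $\pi_1(X)$.

\subsection{The universal pro-$p$ cover.}
Each open subgroup $U$ of $\pi$ determines a connected based cover $X_U$ of $X$.
We put
$$\Rt =\colim_U C^*(X_U).$$
This DGA lies in codegrees $0,\ldots ,D$, and it is augmented by evaluation at the
base point. Deck transformations give an action of $\pi$ on $\Rt$ with open
stabilizers. We have $H^0(\Rt)=k$, and $H^1(\Rt)=0$ since every class in
$H^1(X_U)$ dies in a further cover.

We need to work with intermediate covers, which may be infinite. For a closed
subgroup $N$ of $\pi$ we write
$$R_N=\Rt^N=\colim_{U\supseteq N}C^*(X_U).$$
Thus $R_{\pi}=C^*(X)$ and $R_1=\Rt$. We have $H^1(R_N)=H^1(N)$, so $N$ is
topologically finitely generated if $H^*(R_N)$ is finite dimensional.

\subsection{Modules from representations.}
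Fix $N$, and put $R=R_N$. Let $\Lambda =k[[N]]$ be the completed group algebra, with
augmentation ideal $I$. For a finite continuous $N$-module $V$ we form the
$R$-bimodule
$$\cR (V)=\Hom_N(V,\Rt).$$
Composition with $\eps$ gives a map of bimodules $\cR(V)\lra V^*$, where $R$ acts
on the dual vector space $V^*$ through $\eps$.

\begin{lemma}
\label{lem:reps}
The functor $\cR$ is exact. If $I^{n+1}V=0$ then $\cR(V)$ is built in $n$ steps,
from finitely many copies of $R$. The maps $k\otimes_R\cR(V)\lra V^*$ and
$\cR(V)\otimes_Rk\lra V^*$ are equivalences.
\end{lemma}

\begin{proof}
For $U$ open and normal in $\pi$, the finite group $NU/U$ acts freely on the
simplices of $X_U$. Hence $C^i(X_U)$ is an injective module over it. Exactness
follows by passing to the colimit. Since $\cR(k)=R$, the other statements follow
by filtering $V$ by powers of $I$.
\end{proof}

In particular every $X_U$ is finite, so Subsection \ref{subsec:products} applies to
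each $R_N$.

Suppose $N$ is topologically finitely generated. The modules
$V_n=\Lambda /I^{n+1}$ are then finite, and $\cR(V_n)$ is the sub-bimodule
$$\Rt_n=\{ x\in \Rt \mid I^{n+1}x=0\} .$$
These exhaust $\Rt$, and by exactness
\begin{equation}
\label{eq:layers}
\Rt_n/\Rt_{n-1}\cong \Hom_k(I^n/I^{n+1},R).
\end{equation}
The union $\cO$ of the spaces $V_n^*$ is the space of locally constant functions
on $N$. The map $\Rt \lra \cO$ is $N$-equivariant, and it induces an equivalence
$k\otimes_R\Rt \simeq \cO$.

\subsection{Finite covers.}
The growth of $\Phi_n$ is unchanged on passing to a subgroup of finite index.

\begin{lemma}
\label{lem:finitecover}
Let $M$ be an open normal subgroup of index $l$ in $N$. If $H^*(R_N)$ is finite
dimensional then so is $H^*(R_M)$. Furthermore
$$\dim \Phi_n(R_N)\leq l\dim \Phi_n(R_M) \quad \mbox{and} \quad
\dim \Phi_n(R_M)\leq \dim \Phi_{l(n+1)}(R_N).$$
\end{lemma}

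\begin{proof}
Write $R=R_N$ and $S=R_M=\cR(k[N/M])$. By Lemma \ref{lem:reps}, $S$ is an iterated
extension of $l$ copies of $R$, which gives the first statement. The map of that
lemma is the map of algebras $S\lra \prod_{g\in N/M}k_g$, where $k_g$ denotes $k$
with $s\in S$ acting by $\eps (gs)$. Hence $k\otimes_RS$ and $S\otimes_Rk$ are both
equivalent to $\bigoplus_gk_g$ as $S$-modules. Each $k_g$ has one dimensional
cohomology, so it is equivalent to $k$ \cite[3.9]{DGI}.

The $S$-module $S\otimes_RB_n(R,R,k)$ is built in $n$ steps, and it maps to
$S\otimes_Rk$. Applying $k\otimes_S(\cdot)$ to this map recovers $B_nR\lra BR$, and
identifies $T(R)$ with $l$ copies of $T(S)$. The first inequality follows from Lemma
\ref{lem:build}.

Now let $L=B_n(S,S,k)$. As an $R$-module it is built in at most $l(n+1)$ steps. The
map
$$k\otimes_RL\simeq (k\otimes_RS)\otimes_SL\lra k\otimes_SL$$
is a split epimorphism. By Lemma \ref{lem:build}, the image of $\Phi_{l(n+1)}(R)$
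in $T(S)$ contains $\Phi_n(S)$.
\end{proof}

\subsection{Analytic groups.}
\label{subsec:Lazard}
We use the following results of Lazard \cite{Lazard}; most are also in
\cite[Chapters 4, 7, 8, 12 and Interlude A]{DDMS}.
\begin{enumerate}
\item[(L1)] A topologically finitely generated pro-$p$ group $N$ is $p$-adic
analytic if and only if $\dim k[[N]]/I^n$ is bounded by a polynomial in $n$.
\item[(L2)] An analytic pro-$p$ group of dimension $d$ has a base of neighbourhoods
of $1$ consisting of open normal uniform subgroups. For a uniform group $M$ of
dimension $d$, the ring $\gr_Ik[[M]]$ is polynomial on $d$ generators of degree $1$,
and $\dim H^*(M)=2^d$.
\item[(L3)] Closed subgroups and extensions of analytic pro-$p$ groups are analytic.
Dimension is monotone under inclusions and additive in extensions.
\end{enumerate}

\section{The structure of gci spaces}
\label{sec:structure}

Theorem \ref{thm:structureintro} is the case $N=\pi$ of the following result.

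\begin{thm}
\label{thm:structure}
Let $N$ be a closed subgroup of $\pi$ for which $H^*(R_N)$ is finite dimensional.
For any real number $c$ the following are equivalent.
\begin{enumerate}
\item[(i)] $\dim \Phi_n(R_N)=O(n^c)$.
\item[(ii)] The group $N$ is $p$-adic analytic, of dimension $d$ say, $H^*(\Rt)$ is
finite dimensional, and $\dim T^{\leq n}(\Rt)=O(n^{c-d})$.
\end{enumerate}
\end{thm}

\subsection{Strategy.}
The difficulty is that $\Phi_n$ measures word length, whereas (ii) concerns
codegree. When $N$ is infinite there is no bound on word length in terms of
codegree, so we have to realize classes of $T(\Rt)$ by modules built in a controlled
number of steps. We do this first in codegree $0$, then for the suspensions of
cohomology classes, and finally in general. We continue to write $R=R_N$, and assume
throughout that $H^*(R)$ is finite dimensional.

\subsection{The fundamental group.}

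\begin{lemma}
\label{lem:pi}
We have $\dim \Lambda /I^{n+1}\leq \dim \Phi_n(R)$. In particular, if $\Phi_n(R)$ has
polynomial growth then $N$ is analytic.
\end{lemma}

\begin{proof}
The fibre of $\Rt \lra k$ has cohomology in codegrees $\geq 2$. By Lemma
\ref{lem:degrees}(i), the induced map $\cO =H^0(k\otimes_R\Rt)\lra T^0(R)$ is an
isomorphism. Since $\Rt_n$ is built in $n$ steps, Lemma \ref{lem:build} shows that
the subspace $V_n^*=H^0(k\otimes_R\Rt_n)$ maps into $\Phi_n(R)$. Now apply (L1).
\end{proof}

\subsection{The universal cover is finite.}

\begin{prop}
\label{prop:finite}
If $\Phi_n(R)$ has polynomial growth then $H^*(\Rt)$ is finite dimensional.
\end{prop}

\begin{proof}
By Lemmas \ref{lem:pi} and \ref{lem:finitecover} we may suppose $N$ is uniform, so
that $\gr \Lambda$ is a polynomial ring generated in degree $1$. Suppose the
conclusion is false, and let $j\geq 2$ be the least codegree in which $H^*(\Rt)$ is
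infinite dimensional. Let $W_n$ be the image of $H^j(\Rt_n)\lra H^j(\Rt)$.

We first show that $W_n$ grows at least linearly. Since $I\Rt_n\subseteq \Rt_{n-1}$,
the ring $\gr \Lambda$ acts on the spectral sequence of the filtration $\{ \Rt_n\}$.
This filtration is bounded below and exhaustive, so by \eqref{eq:layers} the graded
module $\bigoplus_nW_n/W_{n-1}$ is a subquotient of
$\bigoplus_n\Hom_k(I^n/I^{n+1},H^j(R))$. Its graded dual is therefore a finitely
generated $\gr \Lambda$-module. Being infinite dimensional, this module is non-zero
in all large degrees. Hence $\dim W_n\geq n-a$ for a constant $a$.

Next, the suspension $H^j(\Rt)\lra T^{j-1}(\Rt)$ has finite dimensional kernel.
Indeed, in the spectral sequence for word length, the kernel is hit by differentials
from words of length $\geq 2$ and codegree $j-2$ in the reduced cohomology of $\Rt$.
The letters of these words lie in codegrees from $2$ to $j-2$, where the cohomology
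is finite dimensional.

We claim that the suspension of $W_n$ lies in the image of
$\Phi_{n+1}(R)\lra T(\Rt)$. Given a cocycle $x\in \Rt_n$ of codegree $j$, form the
modules
$$L=\Rt_n\oplus Re \quad \mbox{and} \quad L'=\Rt \oplus \Rt e, \qquad
\mbox{with } de=x,$$
over $R$ and $\Rt$ respectively. We have maps $L\lra L'\lra k$, the second being
$\eps$ on $\Rt$ and zero on $\Rt e$. The module $L$ is built in $n+1$ steps. Since
$H^*(k\otimes_R\Rt_n)$ lies in codegree $0$, the cell $e$ gives a class in
$H^{j-1}(k\otimes_RL)$, and this maps to the class of $e$ in
$H^{j-1}(k\otimes_{\Rt}L')$. The latter maps to $\pm [x]\in T(\Rt)$, as we see by
lifting $L'\lra k$ to the bar resolution. The claim follows from Lemma
\ref{lem:build}.

There is thus a constant $b\geq 0$ so that the image of $\Phi_{n+1}(R)$ in $T(\Rt)$
contains $n-b$ linearly independent primitives for all $n\geq b$. Taking products as
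in Subsection \ref{subsec:products}, we find
$$\dim \Phi_{n(n+1)}(R)\geq 2^{n-b}.$$
This contradicts polynomial growth.
\end{proof}

\subsection{The codimension is additive.}
\label{subsec:additive}
Suppose now that $H^*(\Rt)$ is finite dimensional. Since $H^1(\Rt)=0$, there is a
quasi-isomorphism of DGAs
$$\phi :A\lra \Rt ,$$
where $A$ is a tensor algebra on a graded vector space of finite type in codegrees
$\geq 2$ \cite{HL}. Because $\Rt$ vanishes above codegree $D$, the image of $\phi$ is
finite dimensional. It is therefore fixed by an open subgroup of $\pi$. In other
words, $\Rt$ is up to homotopy a retract of the cochains on a finite cover.

\begin{prop}
\label{prop:additive}
Suppose $N$ fixes the image of $\phi$. There is an isomorphism
$T(R)\cong \cO \otimes T(A)$ under which
$$V_a^*\otimes T^{\leq b}(A)\subseteq \Phi_{a+b}(R) \quad \mbox{and} \quad
\Phi_n(R)\subseteq V_n^*\otimes T^{\leq n(D-1)}(A).$$
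\end{prop}

\begin{proof}
By hypothesis $\phi$ takes values in $R$, so each $\Rt_a$ is an $(R,A)$-bimodule. We
form the left $R$-modules
$$L_{a,b}=B_b(\Rt_a,A,k)\subseteq L=B(\Rt ,A,k).$$
Since $\phi$ is a quasi-isomorphism, $L\simeq k$. Filter $L_{a,b}$ by the sum of the
word length and the filtration in $\Rt_a$. By \eqref{eq:layers} each subquotient is
the tensor product of $R$ with a complex of vector spaces. Hence $L_{a,b}$ is built
in $a+b$ steps.

The bimodule map $\Rt_a\lra V_a^*$ induces a map
$$k\otimes_RL_{a,b}\lra V_a^*\otimes B_bA,$$
which is an equivalence by Lemma \ref{lem:reps} and induction on $b$. In the colimit
we obtain $T(R)\cong \cO \otimes T(A)$, and the image of $H^*(k\otimes_RL_{a,b})$ is
$V_a^*\otimes \Phi_b(A)$. The first inclusion follows from Lemmas \ref{lem:build} and
\ref{lem:degrees}(iii).

The group $N$ acts on $L$ by maps of $R$-modules, and the induced action on
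$\cO \otimes T(A)$ is by translation on $\cO$. For $g\in N$ the map $g-1:L\lra L$ is
a ghost, since $H^*(L)=k$. As $B_n(R,R,k)$ is built in $n$ steps, any product of
$n+1$ such elements annihilates $\Phi_n(R)$. Thus
$\Phi_n(R)\subseteq V_n^*\otimes T(A)$, and the bound on the codegree comes from
Lemma \ref{lem:degrees}(ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
Under either hypothesis $N$ is analytic and $H^*(\Rt)$ is finite dimensional; for (i)
this is Lemma \ref{lem:pi} and Proposition \ref{prop:finite}. By Lemma
\ref{lem:finitecover}, neither condition changes if we replace $N$ by an open normal
subgroup. We may therefore suppose that $N$ is uniform and fixes the image of $\phi$.
Then $\dim V_n=\binom{n+d}{d}$ by (L2), and $T(A)\cong T(\Rt)$. Proposition
\ref{prop:additive} gives
$$\binom{n+d}{d}\dim T^{\leq n}(\Rt)\leq \dim \Phi_{2n}(R)
\leq \binom{2n+d}{d}\dim T^{\leq 2n(D-1)}(\Rt),$$
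and the equivalence follows.
\end{proof}

\section{A Smith inequality for the bar construction}
\label{sec:Smith}

We now let the cyclic group $C$ of order $p$ act on a connected finite complex $X$,
fixing the base point. The loop space of $X$ is infinite dimensional, so Smith's
inequality does not apply to it. However, each stage $B_n$ of the bar construction is
bounded, and we can factor its map to the whole bar construction through a
truncation whose size we know.

\subsection{Tate cohomology.}
For a complex $L$ of $kC$-modules with bounded cohomology, write $\theta (L)$ for the
Tate hypercohomology group $\hat{H}^0(C;L)$. This is a cohomological functor on the
bounded derived category, with the following properties.
\begin{enumerate}
\item[(T1)] If $L$ is a bounded complex of free modules then $\theta (L)=0$.
\item[(T2)] If $C$ acts trivially on $L$ then $\theta (L)\cong \bigoplus_iH^i(L)$,
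naturally in $L$.
\item[(T3)] In general $\dim \theta (L)\leq \dim H^*(L)$, when the latter is finite.
\end{enumerate}
Property (T2) holds because $\hat{H}^i(C;k)$ is one dimensional for every $i$. For
(T3), we filter $L$ by its truncations and then use that $k$ is the only simple
$kC$-module.

The kernel of $C^*(X)\lra C^*(X^C)$ is a bounded complex of free modules. These three
properties therefore give Smith's inequality $\dim H^*(X^C)\leq \dim H^*(X)$. In
particular each component of $X^C$ is finite.

\subsection{The inequality.}
Let $F$ be the component of $X^C$ containing the base point. Let $\pi$ and $\pi'$ be
the pro-$p$ completions of $\pi_1(X)$ and $\pi_1(F)$, and let $N$ be the kernel of
$\pi'\lra \pi$. We write $\Rt$ for the algebra of Section \ref{sec:covers} formed
from $X$, and $S$ for the algebra $R_N$ formed from $F$.

\begin{prop}
\label{prop:Smith}
Suppose $H^*(\Rt)$ is finite dimensional. Then so is $H^*(S)$, and
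$$\dim \Phi_n(S)\leq \dim T^{\leq n(D-1)}(\Rt)\quad \mbox{for all } n.$$
\end{prop}

\begin{proof}
We may form $\Rt$ using only the $C$-invariant open normal subgroups $U$ of $\pi$,
since these are cofinal. For such a subgroup the action lifts uniquely to an action
on $X_U$ fixing the base point. Let $Y_U=(X_U)^C$, and let $F_U$ be its base
component. By uniqueness of lifts, $C$ acts trivially on the base component of the
preimage of $F$. Hence $F_U$ is the cover of $F$ belonging to the preimage of $U$ in
$\pi'$. By compactness these preimages are cofinal among the open subgroups
containing $N$, so that $S=\colim C^*(F_U)$. Putting $S'=\colim C^*(Y_U)$, we have
equivariant surjections of augmented DGAs
$$\Rt \lra S'\lra S,$$
with trivial action on $S'$ and $S$.

The kernel $K$ of the first map is a bounded complex of free $kC$-modules, since a
filtered colimit of free $kC$-modules is free. The kernel of $B_n\Rt \lra B_nS'$ is
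then also a bounded complex of free modules, because it is filtered by tensor products
having $K$ as a factor. By (T1), the maps $\Rt \lra S'$ and $B_n\Rt \lra B_nS'$ become
isomorphisms on applying $\theta$.

For each $U$ the inclusion $F_U\subseteq Y_U$ has a based retraction, collapsing the
other components to the base point. Hence $C^*(Y_U)\lra C^*(F_U)$ is surjective on
cohomology, and so is the induced map on $B_n$. These properties pass to the colimit.
By (T2) we conclude that
$$\theta (\Rt)\lra \theta (S) \quad \mbox{and} \quad
\theta (B_n\Rt)\lra \theta (B_nS)$$
are surjective. The first of these gives $\dim H^*(S)\leq \dim H^*(\Rt)$, by (T2)
and (T3).

Let $m=n(D-1)$, and let $\tau \subseteq B\Rt$ be the subcomplex consisting of all
elements of codegree $<m$ and the cocycles of codegree $m$. It is $C$-invariant, and
its cohomology is $T^{\leq m}(\Rt)$, which is finite dimensional by Lemma
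\ref{lem:degrees}(iii). By Lemma \ref{lem:degrees}(ii) we have
$B_n\Rt \subseteq \tau$.

Regard $\Phi_n(S)$ as a bounded complex with zero differential and trivial action.
Since $k$ is a field, we may choose a chain map $q:BS\lra \Phi_n(S)$ which in
cohomology is a projection of $T(S)$ onto $\Phi_n(S)$. We obtain a commutative
diagram of complexes of $kC$-modules
$$\begin{array}{ccccc}
B_n\Rt &\lra &\tau &&\\
\downarrow &&\downarrow &&\\
B_nS&\lra &BS&\stackrel{q}{\lra}&\Phi_n(S).
\end{array}$$
The composite along the bottom is surjective in cohomology, and hence on $\theta$ by
(T2). We have seen that the left hand vertical is surjective on $\theta$. Therefore
$\theta (\tau)\lra \theta (\Phi_n(S))$ is surjective, and
$$\dim \Phi_n(S)=\dim \theta (\Phi_n(S))\leq \dim \theta (\tau)
\leq \dim T^{\leq m}(\Rt). \qedhere$$
\end{proof}

This argument makes no assumption about growth. For simply connected $X$ it has the
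following form.

\begin{cor}
If $X$ is simply connected, then
$$\dim k[[\pi']]/I^{n+1}\leq \sum_{i\leq n(D-1)}\dim H_i(\Omega X).$$
If $F$ is also simply connected, then
$$\sum_{i\leq n}\dim H_i(\Omega F)\leq \sum_{i\leq n(D-1)}\dim H_i(\Omega X).$$
\end{cor}

\begin{proof}
Here $\Rt =C^*(X)$ and $S=C^*(F)$. Combine the proposition with Lemma \ref{lem:pi}
and Lemma \ref{lem:degrees}(iii) respectively.
\end{proof}

\section{Fixed sets of gci spaces are gci}
\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose first that $G$ has order $p$. Given a component $F$ of $X^G$, we choose the
base point in $F$ and use the notation of Section \ref{sec:Smith}. Write $\Rt_X$ and
$\Rt_F$ for the cochains on the universal pro-$p$ covers of $X$ and $F$.

By Theorem \ref{thm:structure} for $X$, the group $\pi$ is analytic of some dimension
$d$, the cohomology of $\Rt_X$ is finite dimensional, and
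$\dim T^{\leq n}(\Rt_X)=O(n^{c-d})$. Proposition \ref{prop:Smith} shows that $H^*(S)$
is finite dimensional and that
$$\dim \Phi_n(S)=O(n^{c-d}).$$

We may therefore apply Theorem \ref{thm:structure} to the complex $F$ and the
subgroup $N$ of $\pi'$. We find that $N$ is analytic of some dimension $e$, that
$H^*(\Rt_F)$ is finite dimensional, and that
$$\dim T^{\leq n}(\Rt_F)=O(n^{c-d-e}).$$
Now $\pi'/N$ is a closed subgroup of $\pi$, so by (L3) the group $\pi'$ is analytic
of dimension $d'\leq d+e$. Hence $\dim T^{\leq n}(\Rt_F)=O(n^{c-d'})$. A last
application of Theorem \ref{thm:structure}, to $F$ and the whole group $\pi'$, shows
that $F$ is gci of codimension $\leq c$.

In general, choose subgroups $1=G_0\subset G_1\subset \cdots \subset G_s=G$, each
normal of index $p$ in the next. Given a component $F$ of $X^G$, let $F_i$ be the
component of $X^{G_i}$ containing it. Then $G_{i+1}/G_i$ acts on $F_i$, and $F_{i+1}$
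is a component of the fixed set. By induction each $F_i$ is finite and gci of
codimension $\leq c$.
\end{proof}

\begin{remark}
The hypotheses cannot be relaxed, even when $X$ is contractible.

(i) Only ellipticity at $p$ is inherited. By a theorem of Jones \cite{Jones}, any
compact $\Fp$-acyclic complex is the fixed set of a group of order $p$ on a compact
contractible complex. We may take a wedge of two simply connected mod $\ell$ Moore
spaces with $\ell \neq p$, whose mod $\ell$ loop space homology grows exponentially.

(ii) If the order of $G$ is not a prime power, Oliver \cite{Oliver} showed that every
compact complex of Euler characteristic $1$ is the fixed set of $G$ on a compact
contractible complex. We may take $S^2\vee S^3$, which is not elliptic at any prime.
\end{remark}

\section{Some applications and examples}
\label{sec:examples}

\subsection{Euler characteristics and rational homotopy.}
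Here we restrict to compact complexes, so as to compare $k$ with $\Q$.

\begin{cor}
In Theorem \ref{thm:main}, let $F$ be a compact component of $X^G$. Then
$\chi (F)\geq 0$. If $F$ is simply connected then it is rationally elliptic, and
$\dim \pi_{\mathrm{odd}}(F)\otimes \Q \leq c$.
\end{cor}

\begin{proof}
We know that $F$ is gci of codimension $\leq c$. Let $\pi$ and $\Rt$ be formed from
$F$, and let $d=\dim \pi$. For an open normal uniform subgroup $U$, the spectral
sequence $H^*(U;H^*(\Rt))\Rightarrow H^*(F_U)$ and (L2) give
$$[\pi :U]\cdot |\chi (F)|=|\chi (F_U)|\leq 2^d\dim H^*(\Rt).$$
If $\pi$ is infinite it follows that $\chi (F)=0$.

If $\pi$ is finite, we may replace $F$ by a finite cover and suppose $H^1(F)=0$. The
reduced cochains of $F$ over $\Z_{(p)}$ are then equivalent to a finite complex of
free modules in codegrees $\geq 2$, so their bar construction has cohomology of finite
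type. By the universal coefficient theorem, the rational bar construction has
cohomology of dimension $O(n^c)$ in codegrees $\leq n$. If $W$ is the space of
generators of the minimal Sullivan model of $F$, this cohomology is the free graded
commutative algebra on a desuspension of $W$. Thus $\dim W^{\mathrm{odd}}\leq c$, and
$W$ is finite dimensional by the rational dichotomy \cite[\S 33]{FHTbook}. Finally
$\chi (F)\geq 0$ by a theorem of Halperin \cite[\S 32]{FHTbook}.
\end{proof}

In particular, a closed surface of negative Euler characteristic is never a component
of the fixed set of a $p$-group acting on a product of spheres, or on a simply
connected compact homogeneous space.

\subsection{Centralizers in finite groups.}
For a finite group $\Gamma$, the space $B\Gamma$ is gci in the sense of \cite{BGS} if
$H_*(\Omega (B\Gamma \phat))$ has polynomial growth. Levi \cite{Levi} showed that this
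holds for some groups and fails for others. Theorem \ref{thm:main} gives a local
obstruction.

\begin{cor}
If $B\Gamma$ is gci and $P$ is a $p$-subgroup of $\Gamma$, then $BC_{\Gamma}(P)$ is
gci.
\end{cor}

\begin{proof}
We first replace classifying spaces by finite complexes. Suppose $\Delta$ is a finite
subgroup of $\prod_iU(m_i)$. It acts freely on the product $V$ of the Stiefel
manifolds of isometric embeddings $\C^{m_i}\lra \C^{2m_i}$. We claim that $V/\Delta$
is gci if and only if $B\Delta$ is gci.

Neither condition changes if $\Delta$ is replaced by $O^p(\Delta)$, so we may suppose
that the $p$-completions of both spaces are simply connected. Since $\Delta$ acts
trivially on $H_*(V)$, the sequence $V\lra V/\Delta \lra B\Delta$ remains a fibration
after completion \cite[II.5.1]{BK}. Omitting the completions from the notation, we
obtain fibrations
$$\Omega V\lra \Omega (V/\Delta)\lra \Omega B\Delta \quad \mbox{and} \quad
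\Omega (V/\Delta)\lra \Omega B\Delta \lra V.$$
As $V$ is an iterated sphere bundle, $H_*(\Omega V)$ has polynomial growth and $H_*(V)$
is finite dimensional. The two Serre spectral sequences prove the claim.

Now let $E$ be a faithful unitary representation of $\Gamma$, and let $V$ be the
manifold of isometric embeddings $f:E\lra E\oplus E$. The group $\Gamma$ acts freely
through the domain, and $P$ acts on $X=V/\Gamma$ through the codomain. By the claim,
$X$ is gci. The class of $f$ is fixed by $P$ when there is a homomorphism
$\psi :P\lra \Gamma$ with $gf=f\psi (g)$ for all $g\in P$. The embeddings for which
$\psi$ is the inclusion form a product $V'$ of Stiefel manifolds as above, with $m_i$
the multiplicities of the simple representations of $P$ in $E$. Hence
$V'/C_{\Gamma}(P)$ is a component of $X^P$. It is gci by Theorem \ref{thm:main}, and
we apply the claim again.
\end{proof}

\subsection{Fundamental groups of fixed sets.}
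The bound in Theorem \ref{thm:main} is attained, and the whole codimension may come
from the fundamental group. For example, a generator of $C$ may act on each factor of
$(S^3)^c$ by a rotation, with fixed set a torus of dimension $c$. The group need not
be virtually abelian.

\begin{example}
\label{eg:Heisenberg}
Let $p$ be odd, and let $\lambda$ be a non-trivial character of the group $C$ of order
$p$. Let $C$ act on $S^3=S(\C \oplus \lambda)$, so that the fixed set in
$Y=S^3\times S^3$ is the torus $T^2$. Collapsing the wedge gives an equivariant map
from $Y$ to the one point compactification of $\C \oplus 2\lambda$, which has degree
$\pm 1$ on fixed sets. Pull back the equivariant Bott class. Its restriction to $T^2$
is $(1-\lambda)^2\beta$, up to replacing $\lambda$ by its inverse, where $\beta$ has
Chern number $\pm 1$.

Adding a large representation, we obtain a $C$-vector bundle $W$ over $Y$ whose
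invariant summand over $T^2$ is the sum of a trivial bundle and a line bundle $H$ of
Chern number $\pm 1$. We may suppose the other summands have total rank at least $3$.
A frame for the trivial summand then extends equivariantly over the free cells of $Y$,
by the connectivity of Stiefel manifolds. Let $X$ be the unit sphere bundle of its
orthogonal complement.

The manifold $X$ is a simply connected sphere bundle over $S^3\times S^3$, so it is gci
of codimension $\leq 3$. Its fixed set is the circle bundle of $H$, which is the
Heisenberg nilmanifold. The pro-$p$ fundamental group of this is the Heisenberg group
over the $p$-adic integers, of dimension $3$.
\end{example}

\begin{problem}
Which $p$-adic analytic groups arise from components of fixed sets of $p$-groups in
simply connected gci spaces? Are they all virtually nilpotent?
\end{problem}

\end{document}
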